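\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Nowhere analytic volume functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the volume function of a smooth projective variety can fail to be real analytic at every point of a non-empty open subset of the big cone. This disproves a conjecture of Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa. We give one counterexample of Picard number two and one of dimension three. Both numbers are the smallest possible.
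\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $Y$ be a smooth complex projective variety of dimension $n$, and let $N^1(Y)$ be its real N\'eron--Severi space. The \emph{volume} $\vol(L)=\lim_k n!\,h^0(Y,kL)/k^n$ of line bundles extends to a continuous function on $N^1(Y)$, which is positive exactly on the big cone.

On the big cone this function is of class $C^1$ (\cite{BFJ09}, \cite{LM09}) and locally $C^{1,1}$ (\cite{CT26}, see also \cite{Tos26}). It is piecewise polynomial there when $Y$ is a surface \cite{BKS04}. In general it can be transcendental \cite{KLM13}, and it can oscillate wildly as one approaches the boundary of the cone \cite{FLT}. Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa conjectured that the volume is nevertheless \emph{real analytic on a dense open subset of the big cone} (\cite{ELMNP05} Conjecture~2.18).

To our knowledge, no counterexample was known. We give two.

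\begin{theorem}\label{thm:A}
There is a smooth projective fivefold of Picard number $2$ whose big cone contains a non-empty open set $\mathcal{U}$ such that $\vol$ is not of class $C^5$ on any non-empty open subset of $\mathcal{U}$.
\end{theorem}

\begin{theorem}\label{thm:B}
For each $n\geq 3$, there is a smooth projective variety of dimension $n$ whose big cone contains a non-empty open set $\mathcal{U}$ such that $\vol$ is not of class $C^3$ on any non-empty open subset of $\mathcal{U}$.
\end{theorem}

See Theorem~\ref{thm:five} and Theorem~\ref{thm:three}. The conjecture is trivial in Picard number $1$ and holds in dimension at most $2$ by \cite{BKS04}, so neither bound can be lowered.

The idea behind Theorem~\ref{thm:A} is taken from Xia's use \cite{Xia19} of a construction of Witt Nystr\"om \cite{WN19}. There a potential on $X$ is lifted to $X\times\PP^N$, the Monge--Amp\`ere measure of the lift is an average over a simplex, and an identity on $X$ is extracted by differentiating this average in a parameter. We place three different classes at the vertices of the simplex, and let the simplex stick out of the big cone of $X$. The class upstairs stays big, but the derivative of its volume is an integral along a chord that ends on the boundary of the big cone of $X$. For our $X$, walls accumulate at every point of this boundary, and the integral turns out to be an explicit sum over Farey intervals.

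For Theorem~\ref{thm:B} the lift is replaced by a quotient of a toric variety, namely the resolution of one of Tsuchihashi's cusps \cite{Tsu83}. The role of the rational numbers is then played by the simple closed geodesics on a hyperbolic surface, through a theorem of Mess \cite{Mes07}.

Several ingredients have earlier sources. Split projective bundles have been used to produce pathological divisors since Cutkosky \cite{Cut86}. They give the transcendental example of \cite{KLM13}, and Lesieutre \cite{Les14} uses one to move a boundary phenomenon into the big cone. The flops of Section~\ref{subsec:cy} are studied for general tensors in \cite{HSY}. Sums similar to the one in Appendix~\ref{sec:farey} appear in \cite{Zag99}. The classes $P_h$ ($h\geq 0$) of Section~\ref{subsec:three} are modelled on the nef envelopes of \cite{BdFF12}.

\section{Picard number two}
\subsection{Notations}
We work over $\CC$ and write line bundles additively. We put $t_+=\max\{t,0\}$. The basic properties of the volume are used freely, see \cite{Laz04} Section~2.2.C. In particular, it equals the top self-intersection on nef classes, it does not decrease when an effective class is added, and it is multiplied by the degree under a generically finite pull-back.

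Let
\[
F(a,b,c):=9(a^2b+a^2c+b^2a+b^2c+c^2a+c^2b)+36abc .
\]
Expanding, we find
\begin{equation}\label{eq:wall}
F(a+2c,b+2c,-c)=F(a,b,c)-36c^3 .
\end{equation}

A \emph{Farey interval} is an interval $I=[p/q,p'/q']\subseteq[0,1]$, where $p,q,p',q'$ are integers with $q,q'>0$ and $p'q-pq'=1$. We set
\[
Q_I(x):=(qx-p)(p'-q'x),\qquad m_I:=qq'-pp'\geq 1 ,
\]
and
\begin{equation}\label{eq:Psi}
\Psi(x):=\sum_I \frac{Q_I(x)_+^4}{m_I},\qquad 0<x<1 .
\end{equation}
This function is studied in Appendix~\ref{sec:farey}.

\subsection{A Calabi--Yau threefold}\label{subsec:cy}
Let $V_1=V_2=V_3=V=\CC^3$ and $V_0=\CC^3$. Let $\PP_i$ be the plane of lines in $V_i$, with hyperplane class $H_i$. Let $T$ be a multilinear form on $V_1\times V_2\times V_3\times V_0$, general among those satisfying
\[
T(x_1,x_2,x_3,x_0)=T(x_2,x_3,x_1,x_0).
\]
For $l=0,\ldots,3$, let $X_l\subseteq\prod_{i\neq l}\PP_i$ be the scheme on which $T$ vanishes as a linear form in $x_l$. It is cut out by three equations of degree $(1,1,1)$. Put $X:=X_0$. The cyclic permutation $\sigma$ of the three factors acts on $X$.

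\begin{lemma}\label{lma:flops}
\leavevmode
\begin{enumerate}
\item $X$ is a smooth threefold, $H_1,H_2,H_3$ is a basis of $\Pic X$, and $\sigma$ acts freely on $X$.
\item Each $X_l$ is a normal threefold. If $\{i,j,k,l\}=\{0,1,2,3\}$, there is a birational map $X_l\dashrightarrow X_k$ over $\PP_i\times\PP_j$ which is an isomorphism in codimension one, and under which
\begin{equation}\label{eq:flop}
H_k+H_l=2H_i+2H_j .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The cyclically invariant trilinear forms make up $\Sym^3V^*\oplus\bigwedge^3V^*$. This linear system has no base points, since it contains the cubes of linear forms. So the theorems of Bertini and Lefschetz give the first two assertions. The fixed locus of $\sigma$ in $\PP_1\times\PP_2\times\PP_3$ is the diagonal plane, which misses the intersection of three general members.

(2) Fixing $x_i$ and $x_j$ in $T$ gives a $3\times3$ matrix $T_{ij}(x_i,x_j)$. Let us see which matrices occur at a given point when $T$ varies.

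If $i,j\neq0$, all matrices occur, because multiplication by $x_ix_j$ is an injection $V\to\Sym^3V$. Those of rank at most one have codimension $4$.

If $i=0$, we get the $7$-dimensional space spanned by the symmetric bilinear forms and by $\det(x_j,\cdot,\cdot)$. A tensor $e\otimes f$ lies in this space only if $e\wedge f=0$ or $e(x_j)=f(x_j)=0$. So the matrices of rank at most one form a set of dimension $3$, again of codimension $4$.

As $\PP_i\times\PP_j$ has dimension $4$ and $T$ is general, $T_{ij}$ is generically invertible, never vanishes, and has rank one at finitely many points only. Let $\Delta$ be the scheme $\{\det T_{ij}=0\}$ with these points removed. Taking the kernel of $T_{ij}$ and of its transpose identifies $\Delta$ with the complement of finitely many lines in $X_l$ and in $X_k$. Thus each $X_l$ is a three-dimensional complete intersection, isomorphic to $X$ outside finitely many curves. It is therefore irreducible and normal.

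On $\Delta$ we have an exact sequence
\[
0\to\cO(-H_k)\to V_k\otimes\cO\to V_l^*\otimes\cO(H_i+H_j)\to\cO(H_l+H_i+H_j)\to0 .
\]
Taking determinants gives \eqref{eq:flop}.
\end{proof}

We identify $N^1(X)$ with the space of real quadratic forms in two variables $u,v$ by
\[
H_1=u^2,\qquad H_2=v^2,\qquad H_3=(u+v)^2 .
\]
Let $\tau_0$ be the cone spanned by $u^2$, $v^2$ and $(u-v)^2$. For a Farey interval $I$, let $\ell_I$ be the linear function on $N^1(X)$ such that $\ell_I((u-xv)^2)=Q_I(x)$ for all $x$. Then $\ell_I(u^2)=-pp'$ and $\ell_I(v^2)=-qq'$, and $\ell_I\leq0$ on $\tau_0$.

\begin{proposition}\label{prop:volX}
\leavevmode
\begin{enumerate}
\item The big classes on $X$ are the positive definite forms. The volume of $aH_1+bH_2+cH_3$ is symmetric in $a,b,c$.
\item On $\tau_0$ the volume agrees with a cubic polynomial $F_0$. If a positive definite form $D$ lies on a segment joining a point of $\tau_0$ to $(u-xv)^2$, where $0<x<1$, then
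\[
\vol_X(D)=F_0(D)+36\sum_I\ell_I(D)_+^3 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Call a triple $(D_1,D_2,D_3)$ in $\Pic X$ \emph{good} if some composition $X\dashrightarrow X_l$ of the maps in Lemma~\ref{lma:flops} takes it to the three hyperplane classes, in some order. These maps preserve spaces of sections. On each $X_l$ the hyperplane classes are nef, with $H_i^3=0$, $H_i^2H_j=3$ and $H_iH_jH_k=6$. So for a good triple,
\begin{equation}\label{eq:good}
\vol_X(aD_1+bD_2+cD_3)=F(a,b,c),\qquad a,b,c\geq0 .
\end{equation}
By \eqref{eq:flop}, the triple $(D_1,D_2,2D_1+2D_2-D_3)$ is then good as well. Since
\[
2e^2+2f^2-(e+f)^2=(e-f)^2,
\]
we obtain in this way all triples $(e^2,f^2,(e+f)^2)$, where $e,f$ is a basis of $\ZZ u+\ZZ v$. The cones they span are the triangles of the Farey tessellation, which cover the cone of positive definite forms.

(1) By \eqref{eq:good}, the volume is positive on this cone and vanishes on the rays $\RR_+e^2$. These rays are dense in the boundary, so no boundary class is big. As the big cone is convex, no class outside is big either. The description is invariant under $\mathrm{GL}_2(\ZZ)$, which gives the symmetry.

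(2) The edges of the tessellation that such a segment can cross are spanned by $(qu-pv)^2$ and $(q'u-p'v)^2$, for Farey intervals $I=[p/q,p'/q']$. The function $\ell_I$ vanishes on this edge. It takes the value $1$ at $((q+q')u-(p+p')v)^2$, the third vertex of the triangle on the side away from $\tau_0$. By \eqref{eq:wall} and \eqref{eq:good}, crossing the edge adds $36\ell_I^3$ to the polynomial that represents the volume. Finally, $\ell_I(D)>0$ exactly when the edge has been crossed.
\end{proof}

\subsection{Lifting over a simplex}
In \cite{WN19} and \cite{Xia19}, the potentials at the vertices of the simplex belong to one class and the lift lives on $X\times\PP^N$. With the classes $H_1,H_2,H_3$ at the vertices, the product becomes the bundle of one-dimensional quotients
\[
\widetilde{Y}:=\PP(H_1\oplus H_2\oplus H_3)\to X .
\]
Let $\xi$ be its tautological class. We omit the pull-back from $X$ in the notation. The push-forward formula of Witt Nystr\"om has the following well-known algebraic counterpart, compare \cite{KLM13}.

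\begin{proposition}\label{prop:lift}
For $s>0$ and $D\in N^1(X)$,
\[
\vol_{\widetilde{Y}}(s\xi+D)=20\int_{\substack{t_1,t_2,t_3\geq0\\ t_1+t_2+t_3=s}}\vol_X\Big(D+\sum_it_iH_i\Big)\,\mathrm{d}t_1\,\mathrm{d}t_2 .
\]
\end{proposition}
\begin{proof}
By homogeneity and continuity, we may take $s$ and $D$ integral. Then
\[
h^0(\widetilde{Y},k(s\xi+D))=\sum_{\substack{m_1,m_2,m_3\geq 0\\ m_1+m_2+m_3=ks}}h^0\Big(X,kD+\sum_im_iH_i\Big).
\]
Each term is $O(k^3)$, uniformly in $m$. The $H_i$ are effective and generate $\Pic X$, so $h^0$ is monotone in each coordinate. Comparing with multiples of nearby rational classes, we see that when $m/k\to t$, the corresponding term divided by $k^3$ tends to $\vol_X(D+\sum t_iH_i)/3!$. Dominated convergence gives the formula, with the constant $5!/3!=20$.
\end{proof}

The action of $\sigma$ lifts to $\widetilde{Y}$ by permuting the three summands, and the lifted action is free. So
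\[
Y:=\widetilde{Y}/\langle\sigma\rangle
\]
is a smooth projective fivefold. The space $N^1(Y)$ is the invariant part of $N^1(\widetilde{Y})$, which has the basis $\xi$, $H_1+H_2+H_3$. On it, $\vol_Y=\frac13\vol_{\widetilde{Y}}$.

\subsection{Non-analyticity}
The following is a precise form of Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:five}
For $0<r<1/3$, the class
\[
\alpha_r:=(1+3r)\xi-r(H_1+H_2+H_3)\in N^1(Y)
\]
is big. Write $r=x/(1+x+x^2)$ with $0<x<1$. There is a polynomial $R$ such that
\begin{equation}\label{eq:main}
\frac{\mathrm{d}}{\mathrm{d}r}\vol_Y(\alpha_r)=\frac{40\,\big(R(x)+9\Psi(x)\big)}{(1+x+x^2)^4}.
\end{equation}
The function $\vol_Y$ is not of class $C^5$ on any non-empty open subset of the open cone $\mathcal{U}=\{t\alpha_r:t>0,\ 0<r<1/3\}$.
\end{theorem}
\begin{proof}
\textbf{Step 1}. We reduce to an integral along a line. By Proposition~\ref{prop:lift},
\[
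\vol_Y(\alpha_r)=\frac{20}{3}\int_{\substack{a+b+c=1\\ a,b,c\geq-r}}\vol_X(aH_1+bH_2+cH_3)\,\mathrm{d}a\,\mathrm{d}b>0 .
\]
The integrand is continuous and symmetric, so the three sides of the triangle contribute equally to the derivative in $r$. On the side $c=-r$, the class in the integrand is the form
\begin{equation}\label{eq:side}
(a-r)u^2-2r\,uv+(b-r)v^2,\qquad a+b=1+r .
\end{equation}
It is positive definite only if $a,b>r$, so we may integrate over the whole line. Using also the symmetry in $a$ and $b$, we get
\[
\frac{\mathrm{d}}{\mathrm{d}r}\vol_Y(\alpha_r)=40\int_{a\geq(1+r)/2}\vol_X\big(aH_1+(1+r-a)H_2-rH_3\big)\,\mathrm{d}a .
\]

\textbf{Step 2}. Put $\lambda=(1+x+x^2)^{-1}$, so that $\lambda x=r$ and $\lambda(1+x^2)=1-r$. The positive definite forms \eqref{eq:side} with $a\geq b$ are the forms $\lambda D_t$, where
\[
D_t:=(u-xv)^2+t(v^2-u^2),\qquad 0<t\leq t_0:=\frac{1-x^2}{2}.
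\]
Here $|\mathrm{d}a|=\lambda\,\mathrm{d}t$, so the derivative equals $40\lambda^4\int_0^{t_0}\vol_X(D_t)\,\mathrm{d}t$. Since
\[
D_{t_0}=\frac{(1-x)^2}{2}(u^2+v^2)+x(u-v)^2\in\tau_0 ,
\]
Proposition~\ref{prop:volX}(2) applies to each $D_t$. We have $\ell_I(D_t)=Q_I(x)-tm_I$, and this is non-positive at $t=t_0$. Hence
\[
36\int_0^{t_0}\ell_I(D_t)_+^3\,\mathrm{d}t=9\,\frac{Q_I(x)_+^4}{m_I}.
\]
Summing these non-negative terms, we get \eqref{eq:main} with $R(x)=\int_0^{t_0}F_0(D_t)\,\mathrm{d}t$.

\textbf{Step 3}. The map $x\mapsto r$ is an analytic diffeomorphism from $(0,1)$ onto $(0,1/3)$. If $\vol_Y$ were $C^5$ on a non-empty open subset of $\mathcal{U}$, then by homogeneity and \eqref{eq:main}, $\Psi$ would be $C^4$ on some interval. This contradicts Proposition~\ref{prop:farey}.
\end{proof}

\section{Dimension three}
\subsection{Notations}\label{subsec:cusp}
The notation of this section is independent of the previous one. Let $\Lambda=\ZZ^3$, let $M$ be the dual lattice, and let
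\[
\mathbf{q}(x)=3x_0^2-x_1^2-x_2^2,\qquad C=\{x\in\RR^3:\mathbf{q}(x)>0,\ x_0>0\}.
\]
Let $\Gamma$ be a torsion-free subgroup of finite index in $\mathrm{SO}(\mathbf{q},\ZZ)$ preserving $C$. Since $\mathbf{q}$ has no non-trivial rational zero, $S:=(C/\RR_+)/\Gamma$ is a closed oriented hyperbolic surface.

We recall the cusp attached to $(C,\Gamma)$, see \cite{Tsu83} and \cite{Oda88} Section~4.2. Take a $\Gamma$-invariant non-singular fan $\cF$ with support $C\cup\{0\}$ and finitely many orbits of cones. We choose it to carry a positive, $\Gamma$-invariant, integral, strictly concave piecewise linear function $G_0$. Such a fan is obtained by subdividing the fan over the faces of the convex hull of $C\cap\Lambda$. After replacing $\Gamma$ by a subgroup of finite index, we may assume that $g\kappa\cap\kappa=\{0\}$ for all $\kappa\in\cF$ and $g\in\Gamma\setminus\{1\}$.

The quotient by $\Gamma$ of a neighbourhood of the toric boundary in the toric variety of $\cF$ is a complex manifold $U$. It contains a compact simple normal crossing divisor $E=\sum_\rho E_\rho$, indexed by the orbits of rays of $\cF$. Here $E_\rho$ is the smooth projective toric surface given by the star of $\rho$. There is a proper map $\nu:U\to W$ which contracts $E$ to an isolated normal singular point and is an isomorphism elsewhere.

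By a \emph{PL function} we mean a function on $C$ which is linear on each cone of the fan. An invariant PL function $\psi$ is identified with the $\RR$-divisor $\sum_\rho\psi(e_\rho)E_\rho$, where $e_\rho$ is the primitive generator of $\rho$. Thus $G_0$ is an effective divisor with support $E$, and $-G_0$ is $\nu$-ample.

A PL function $\varphi$ is \emph{quasi-invariant} if $\varphi\circ g-\varphi$ is linear for all $g\in\Gamma$. These differences form a cocycle, whose class is denoted by $c(\varphi)\in H^1(\Gamma,M_\RR)$. We have $c(\varphi)=0$ if and only if $\varphi$ is invariant up to a linear function.

Let $\alpha$ be a real combination of line bundles defined near $E$. The numerical class of $\alpha|_{E_\rho}$ is a PL function on the star of $\rho$, up to a linear function. Its bends along the two-dimensional cones are the degrees of $\alpha$ on the corresponding curves. Since $C$ is simply connected, these local functions glue to a quasi-invariant PL function $\varphi_\alpha$, unique up to a linear function. Put $c(\alpha):=c(\varphi_\alpha)$. For a divisor supported on $E$, we recover the invariant function above. Blowing up strata of $E$ subdivides the fan, and pulling back does not change $\varphi_\alpha$.

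We need three standard facts about toric surfaces.
\begin{enumerate}
\item[(T1)] If $\varphi_\alpha$ is convex near $\rho$, then $\alpha|_{E_\rho}$ is nef.
\item[(T2)] Let $\ell\neq 0$ be a linear form vanishing on $\rho$ such that $|\ell|$ is PL near $\rho$. Then $|\ell|$ defines a positive multiple $f_\rho$ of the fibre class of a ruling of $E_\rho$, so $f_\rho^2=0$. The number $\alpha\cdot f_\rho$ is a positive multiple of the jump of the slope of $\varphi_\alpha|_{\ker\ell}$ at $\rho$.
\item[(T3)] If the restriction of $\varphi_\alpha$ to some plane containing $\rho$ is convex near $\rho$, then $-\alpha|_{E_\rho}$ is not big.
\end{enumerate}
For (T3), note that $-\alpha|_{E_\rho}$ is big exactly when some linear function equals $\varphi_\alpha$ on $\rho$ and is strictly larger at the other points near $\rho$.

\subsection{Algebraization}
\begin{proposition}\label{prop:alg}
There is a smooth projective threefold $Y$ containing a neighbourhood of $E$ in $U$ as an analytic open subset, such that:
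\begin{enumerate}
\item the linear map $c:N^1(Y)\to H^1(\Gamma,M_\RR)$ is surjective;
\item there is an ample class $A_0$ with $\varphi_{A_0}=-G_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose finitely many integral cocycles whose classes span $H^1(\Gamma,M_\RR)$. As $\Gamma$ acts freely on the rays, each of them comes from an integral quasi-invariant PL function. The associated toric line bundle is $\Gamma$-linearized by the characters in the cocycle, so it descends to $U$. We obtain line bundles $L_i$ on $U$ such that the $c(L_i)$ span. The sheaves $\mathcal{M}_i=\nu_*L_i$ are coherent, and invertible away from the singular point.

Isolated singularities are algebraic (\cite{Art69} Theorem~3.8), so the germ of $W$ is the analytic germ of a variety $Z$ at a point $z$. By \cite{Elk73} Th\'eor\`eme~3, a finite $\widehat{\cO}_{Z,z}$-module which is locally free on the punctured spectrum is the completion of a finite module over the henselization. After replacing $Z$ by an \'etale neighbourhood of $z$, there are therefore coherent algebraic sheaves $\mathcal{N}_i$ with the same completions at $z$ as the $\mathcal{M}_i$. Finite modules over a Noetherian local ring with isomorphic completions are isomorphic, so $\mathcal{N}_i^{\mathrm{an}}\cong\mathcal{M}_i$ near $z$. Compactifying and resolving away from $z$, we may assume that $Z$ is projective and smooth outside $z$, and that the $\mathcal{N}_i$ are defined on $Z$.

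Since $-G_0$ is $\nu$-ample, $\nu$ is the blow-up of the ideal $\nu_*\cO(-mG_0)$ for large $m$. This ideal is primary to the maximal ideal, hence algebraic. Let $\pi:Y\to Z$ be its blow-up. The reflexive hull of $\pi^*\mathcal{N}_i$ is a line bundle on $Y$, which near $E$ differs from $L_i$ by a divisor supported on $E$. This proves (1). For (2), take $A_0=\pi^*H-G_0$ with $H$ sufficiently ample.
\end{proof}

\subsection{Closed geodesics}
Let $\gamma$ be a simple closed geodesic on $S$. Its lifts are pairwise disjoint sets of the form $C\cap\ker\ell$, with $\ell$ a linear form. The plane $\ker\ell$ is rational, being orthogonal to the fixed line of an element of $\Gamma$. Fix a point of $C$ on none of the lifts. Normalize each $\ell$ to be a unit covector that is negative at this point, and put
\[
\phi_\gamma:=\sum_{\text{lifts of }\gamma}\ell_+ .
\]
The sum is locally finite. The function $\phi_\gamma$ is convex, it is linear on each component of the complement of the lifts, and it equals $|\ell|/2$ plus a linear function near the lift $\ker\ell$. Changing the base point changes $\phi_\gamma$ by a linear function, so $\phi_\gamma$ is quasi-invariant.

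\begin{theorem}[Mess, Kerckhoff, Thurston]\label{thm:mess}
The classes $w\,c(\phi_\gamma)$, with $w>0$ and $\gamma$ a simple closed geodesic, are dense in $H^1(\Gamma,M_\RR)$.
\end{theorem}
Indeed, the map $w\gamma\mapsto w\,c(\phi_\gamma)$ extends to a continuous bijection from the space of measured geodesic laminations of $S$ onto $H^1(\Gamma,M_\RR)$. See \cite{Mes07}, and \cite{Ker85}, where it appears as the infinitesimal earthquake map. Weighted simple closed geodesics are dense among measured laminations \cite{FLP79}.

\begin{lemma}\label{lma:bounds}
Let $A\in N^1(Y)$ be such that $A$ and $2A_0-A$ are ample and $c(A)=w\,c(\phi_\gamma)$, where $w>0$. Normalize $\varphi_A$ so that $\psi:=w\phi_\gamma-\varphi_A$ is invariant. Then for some $\epsilon>0$,
\[
\epsilon G_0\leq\psi\leq2G_0 .
\]
\end{lemma}
\begin{proof}
Since $S$ is compact, a continuous invariant function on $C$ which is homogeneous of degree one is $O(\sqrt{\mathbf{q}})$. So it extends continuously by $0$ to $\partial C$. If it is convex on a convex subcone whose closure is generated by vectors of $\partial C$, it is therefore non-positive on this subcone. This applies to $C$ itself, and to each component of the complement of the lifts of $\gamma$.

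The function $\psi-2G_0=w\phi_\gamma+\varphi_{2A_0-A}$ is convex on $C$, hence non-positive. For small $\epsilon>0$, the class $A+\epsilon G_0$ is ample. Then $\epsilon G_0-\psi=\varphi_{A+\epsilon G_0}-w\phi_\gamma$ is convex on each of the components, hence non-positive.
\end{proof}

\subsection{Non-analyticity}\label{subsec:three}
Let
\[
\mathcal{U}:=\{A+3G_0: A\text{ and }2A_0-A\text{ are ample}\}.
\]
This is a non-empty open subset of the big cone of $Y$.

\begin{theorem}\label{thm:three}
For a dense set of classes $\alpha\in\mathcal{U}$, there are $\beta\in N^1(Y)$, a polynomial $p$ and a constant $b>0$ such that, for small $|h|$,
\begin{align}
\vol(\alpha+h\beta)&=p(h) &&\text{if } h\geq0,\label{eq:right}\\
\vol(\alpha+h\beta)&\geq p(h)+b|h|^3 &&\text{if } h<0.\label{eq:left}
\end{align}
\end{theorem}

Let us first deduce Theorem~\ref{thm:B}. If $\vol$ were $C^3$ near such a class $\alpha$, then \eqref{eq:right} and Taylor's formula would give $\vol(\alpha+h\beta)-p(h)=o(|h|^3)$, contradicting \eqref{eq:left}. This settles $n=3$. For $n>3$, take $Y\times\PP^{n-3}$. Its N\'eron--Severi space is $N^1(Y)\oplus\RR$, and the volume of $(\alpha,t)$ is $\binom{n}{3}t^{n-3}\vol(\alpha)$ for $t>0$.

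The proof of Theorem~\ref{thm:three} uses two general lemmata. In both, $Y'$ is a smooth projective threefold.

\begin{lemma}\label{lma:upper}
Let $P\in N^1(Y')$ be nef and big, and let $D$ be an effective $\RR$-divisor with $P^2\cdot D=0$. Then $\vol(P+D)=P^3$.
\end{lemma}
\begin{proof}
Clearly $\vol(P+D)\geq P^3$. Fujita approximation and the Khovanskii--Teissier inequality (\cite{Laz04} Theorems~11.4.4 and~1.6.1) give
\[
\vol(P+D)^{1/3}(P^3)^{2/3}\leq P^2\cdot(P+D)=P^3 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lma:lower}
Let $L=A+D$, where $A\in N^1(Y')$ is nef and $D$ is an effective $\RR$-divisor with smooth components $D_i$. If no $-L|_{D_i}$ is big, then $\vol(L)\geq L^3$.
\end{lemma}
\begin{proof}
After adding a small ample class to $L$ and $A$, we may assume that $A$ is ample and no $-L|_{D_i}$ is pseudo-effective. These conditions are open, so by continuity and homogeneity we may take $A$ and $D$ integral. Choose nef classes $\eta_i$ on $D_i$ with $L\cdot\eta_i>0$. Then also $A\cdot\eta_i>0$.

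We pass from $kA$ to $kL$ by adding one component at a time, through divisors $B=jL+(k-j)A+D'$ with $0\leq j\leq k$ and $0\leq D'\leq D$. For large $k$, all of them satisfy $(K_{D_i}-B)\cdot\eta_i<0$. So $H^2(D_i,B)=0$ by Serre duality, and $H^2(Y',B-D_i)\to H^2(Y',B)$ is surjective. Since $H^2(Y',kA)=0$ for large $k$, we get $H^2(Y',kL)=0$. Hence $h^0(kL)\geq\chi(kL)$, and Riemann--Roch gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The map $c$ is surjective, hence open. By Theorem~\ref{thm:mess}, the classes $\alpha=A+3G_0\in\mathcal{U}$ with $c(A)=w\,c(\phi_\gamma)$ for some $w>0$ and some $\gamma$ are dense in $\mathcal{U}$. Fix one of them. As $S$ has genus at least two, there is a simple closed geodesic $\delta$ disjoint from $\gamma$. Choose $\beta\in N^1(Y)$ with $c(\beta)=c(\phi_\delta)$.

\textbf{Step 1}. We construct an invariant function $G$ concentrated near $\delta$.

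Let $\tilde{\delta}=C\cap\ker\ell$ be a lift of $\delta$, with $\ell$ now taken rational. Let $\pr$ be the $\mathbf{q}$-orthogonal projection onto $\ker\ell$. It is rational and maps $C$ onto $\tilde{\delta}$. For a large integer $K$, put
\[
\chi:=\big(G_0\circ\pr-K|\ell|\big)_+ .
\]
This function is invariant under the stabilizer of $\tilde{\delta}$. The set $\{\chi>0\}$ is an open convex cone containing $\tilde{\delta}$, and $\chi$ is concave on it. As $G_0=O(\sqrt{\mathbf{q}})$, this set lies within hyperbolic distance $O(1/K)$ of $\tilde{\delta}$. So for large $K$, the supports of the translates of $\chi$, one for each lift of $\delta$, are disjoint from each other and from the lifts of $\gamma$. Let $G$ be the sum of these translates.

On $\tilde{\delta}$ we have $G=G_0$. This restriction is concave. It is not linear, because a hyperbolic element fixes no non-zero linear function on the plane of its axis.

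The functions $\phi_\gamma$, $\phi_\delta$ and $G$ bend along finitely many orbits of rational polyhedral walls. A non-singular fan can be made compatible with a rational hyperplane by repeated star subdivisions of two-dimensional cones \cite{DCP85}. We do this in a representative of each orbit of maximal cones, and transport the subdivisions by $\Gamma$. We obtain a sequence $\mu:Y'\to Y$ of blow-ups of strata, such that the three functions are PL for the new fan. From now on, $\rho$ runs over the rays of this fan and $E_\rho$ lies in $Y'$.

\textbf{Step 2}. We prove \eqref{eq:right}.

Put $A_h=A+h\beta$, which is ample for small $|h|$. Normalize $\varphi_A$ and $\varphi_\beta$ so that
\[
\psi_h:=w\phi_\gamma+h\phi_\delta-\varphi_A-h\varphi_\beta
\]
is invariant for all $h$. By Lemma~\ref{lma:bounds}, for small $|h|$ we have
\begin{equation}\label{eq:psih}
\tfrac{\epsilon}{2}G_0\leq\psi_h\leq3G_0 .
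\end{equation}
Define
\[
P_h:=\mu^*A_h+\psi_h\in N^1(Y'),\qquad p(h):=P_h^3 .
\]
Then $p$ is a polynomial, $P_h$ is big, and $\varphi_{P_h}=w\phi_\gamma+h\phi_\delta$. By \eqref{eq:psih},
\begin{equation}\label{eq:decomp}
\mu^*(\alpha+h\beta)-P_h=3G_0-\psi_h
\end{equation}
is an effective divisor supported on $\bigcup E_\rho$.

The lifts of $\gamma$ and $\delta$ are pairwise disjoint. So near each ray, $\varphi_{P_h}$ is a linear function plus a multiple of the absolute value of a linear form vanishing on this ray. By (T2), whatever the sign of $h$,
\begin{equation}\label{eq:orth}
P_h^2\cdot E_\rho=0\qquad\text{for all }\rho .
\end{equation}

Let $h\geq0$. Then $P_h$ is non-negative on curves inside $\bigcup E_\rho$ by (T1). It is non-negative on all other curves because $\mu^*A_h$ is nef and $\psi_h$ is effective. So $P_h$ is nef. Now \eqref{eq:right} follows from \eqref{eq:decomp}, \eqref{eq:orth} and Lemma~\ref{lma:upper}.

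\textbf{Step 3}. Let $h<0$ and $s>0$ be small, and put $L:=P_h-sG$. We claim that
\begin{equation}\label{eq:morse}
\vol(\alpha+h\beta)\geq\vol(L)\geq L^3 .
\end{equation}

The first inequality follows from \eqref{eq:decomp}. For the second, write $L=\mu^*A_h+(\psi_h-sG)$, where the last term is effective by \eqref{eq:psih}. By Lemma~\ref{lma:lower} and (T3), it is enough to find, for each $\rho$, a plane containing $\rho$ on which
\[
\varphi_L=w\phi_\gamma+h\phi_\delta-sG
\]
is convex near $\rho$. Up to the action of $\Gamma$, there are four cases.
\begin{itemize}
\item $\rho$ lies outside the support of $G$. Near $\rho$, the function $\varphi_L$ is $w\phi_\gamma$ plus a linear function, so any plane works.
\item $\rho\subseteq\tilde{\delta}$. On $\ker\ell$, the function $\varphi_L$ is $-sG_0$ plus a linear function, so this plane works.
\item $\rho\subseteq\{\chi>0\}\setminus\tilde{\delta}$. Near $\rho$, the function $\varphi_L$ is $-s\chi$ plus a linear function, so any plane works.
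\item $\rho$ lies on the boundary of the convex cone $\{\chi>0\}$. On a supporting plane, $\chi$ vanishes and $\varphi_L$ is linear near $\rho$.
\end{itemize}
This proves \eqref{eq:morse}.

\textbf{Step 4}. It remains to compute $L^3$. By \eqref{eq:orth},
\[
L^3=p(h)+3s^2\,P_h\cdot G^2-s^3G^3 .
\]
Let $E_\rho$ be a component of $G$. Then $\rho$ lies on no lift of $\gamma$. If it lies on no lift of $\delta$ either, $P_h|_{E_\rho}$ is numerically trivial. Otherwise $P_h|_{E_\rho}=hf_\rho$, with $f_\rho$ as in (T2) and independent of $h$. Hence
\[
P_h\cdot G^2=h\sum_\rho G(e_\rho)\,(G\cdot f_\rho),
\]
where the sum is over the orbits of rays contained in lifts of $\delta$. Since $G|_{\tilde{\delta}}$ is positive, concave and not linear, (T2) shows that all the terms are non-positive and at least one is negative. So $P_h\cdot G^2=b_0|h|$ for a constant $b_0>0$.

Fix $\eta>0$ with $\eta G^3<3b_0$ and take $s=\eta|h|$. Then
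\[
L^3=p(h)+\eta^2(3b_0-\eta G^3)|h|^3 .
\]
Together with \eqref{eq:morse}, this is \eqref{eq:left}.
\end{proof}

\appendix
\section{A sum over Farey intervals}\label{sec:farey}
We study the function $\Psi$ defined in \eqref{eq:Psi}. Two Farey intervals are either nested or have disjoint interiors. The length of $I=[p/q,p'/q']$ is $|I|=1/(qq')$. The function $Q_I$ is positive exactly in the interior of $I$, and $Q_I\leq|I|/4$.

The intervals containing a given $x$ in their interior form a chain, so their lengths are reciprocals of distinct integers. As $m_I\geq1$, it follows that for $0<d\leq1$,
\begin{equation}\label{eq:tail}
\sum_{|I|\leq d}\frac{Q_I(x)_+^4}{m_I}\leq\sum_{k\geq1/d}k^{-4}=O(d^3),
\end{equation}
uniformly in $x$. In particular, the series \eqref{eq:Psi} converges.

\begin{proposition}\label{prop:farey}
Let $x_0=p/q\in(0,1)$ be a rational number in lowest terms. There is a polynomial $\Pi$ such that
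\begin{equation}\label{eq:log}
\Psi(x_0+h)=\Pi(h)+\frac{h^4\log(1/h)}{q^2-p^2}+O(h^4),\qquad h\to0+ .
\end{equation}
Consequently, $\Psi$ is not of class $C^4$ on any interval.
\end{proposition}
\begin{proof}
We sort the intervals that contain $x=x_0+h$ in their interior by their left endpoint.

Only finitely many Farey intervals contain $x_0$ in their interior. For small $h$, they contribute a polynomial $\Pi(h)$.

The Farey intervals with left endpoint $x_0$ are
\[
I_j=[p/q,p_j/q_j],\qquad p_j=p_0+jp,\quad q_j=q_0+jq\qquad(j\geq0),
\]
where $I_0$ is the largest one. We have
\[
Q_{I_j}(x)=h(1-qq_jh),\qquad m_{I_j}=(q^2-p^2)j+m_{I_0}.
\]
Since $(1-y)^4=1+O(y)$ on $[0,1]$, these intervals contribute
\[
h^4\sum_{j:\,qq_jh<1}\frac{(1-qq_jh)^4}{(q^2-p^2)j+m_{I_0}}=\frac{h^4\log(1/h)}{q^2-p^2}+O(h^4).
\]

Each remaining interval is contained in a Farey interval $[p_{j+1}/q_{j+1},p_j/q_j]$ that contains $x$. Then $q_j$ is comparable to $1/h$, so the length is $O(h^2)$. By \eqref{eq:tail}, these intervals contribute $O(h^6)$. This proves \eqref{eq:log}.

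Suppose that $\Psi$ is $C^4$ near $x_0$. By \eqref{eq:log}, the Taylor polynomial of order three of $\Psi(x_0+h)-\Pi(h)$ vanishes. So this function is $O(h^4)$, which contradicts \eqref{eq:log}. As the rational numbers are dense, the last assertion follows.
\end{proof}

\begin{thebibliography}{ELMNP05}

\bibitem[Art69]{Art69} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[BKS04]{BKS04} Th.~Bauer, A.~K\"uronya and T.~Szemberg, \emph{Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. 576 (2004).

\bibitem[BdFF12]{BdFF12} S.~Boucksom, T.~de Fernex and C.~Favre, \emph{The volume of an isolated singularity}, Duke Math. J. 161 (2012).

\bibitem[BFJ09]{BFJ09} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).

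\bibitem[CT26]{CT26} J.~Cao and V.~Tosatti, \emph{Regularity of the volume function}, preprint, 2026.

\bibitem[Cut86]{Cut86} S.~D.~Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. 53 (1986).

\bibitem[DCP85]{DCP85} C.~De Concini and C.~Procesi, \emph{Complete symmetric varieties II}, Adv. Stud. Pure Math. 6 (1985).

\bibitem[ELMNP05]{ELMNP05} L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye and M.~Popa, \emph{Asymptotic invariants of line bundles}, Pure Appl. Math. Q. 1 (2005).

\bibitem[Elk73]{Elk73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973).

\bibitem[FLP79]{FLP79} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[FLT]{FLT} S.~Filip, J.~Lesieutre and V.~Tosatti, \emph{The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds}, arXiv preprint.

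\bibitem[HSY]{HSY} M.~Hoff, I.~Stenger and J.~I.~Y\'a\~nez, \emph{Movable cones of complete intersections of multidegree one on products of projective spaces}, arXiv preprint.

\bibitem[Ker85]{Ker85} S.~Kerckhoff, \emph{Earthquakes are analytic}, Comment. Math. Helv. 60 (1985).

\bibitem[KLM13]{KLM13} A.~K\"uronya, V.~Lozovanu and C.~Maclean, \emph{Volume functions of linear series}, Math. Ann. 356 (2013).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 42 (2009).

\bibitem[Les14]{Les14} J.~Lesieutre, \emph{The diminished base locus is not always closed}, Compos. Math. 150 (2014).

\bibitem[Mes07]{Mes07} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[Oda88]{Oda88} T.~Oda, \emph{Convex bodies and algebraic geometry}, Springer, 1988.

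\bibitem[Tos26]{Tos26} V.~Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

\bibitem[Tsu83]{Tsu83} H.~Tsuchihashi, \emph{Higher dimensional analogues of periodic continued fractions and cusp singularities}, T\^ohoku Math. J. 35 (1983).

\bibitem[WN19]{WN19} D.~Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).

\bibitem[Xia19]{Xia19} M.~Xia, \emph{Integration by parts formula for non-pluripolar product}, arXiv preprint, 2019.

\bibitem[Zag99]{Zag99} D.~Zagier, \emph{From quadratic functions to modular functions}, in: Number theory in progress, Vol.~2, de Gruyter, 1999.

\end{thebibliography}

\end{document}
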